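\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\N}{\mathbf{N}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\covol}{covol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
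\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The conjectured lower bound for the number of sextic extensions of an arbitrary number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every number field has at least $(c-o(1))X$ sextic extensions with Galois group $S_6$ and discriminant of norm less than $X$, where $c$ is the constant predicted by Bhargava. In degree six this raises the exponents of Ellenberg--Venkatesh and of Bhargava--Shankar--Wang to the conjectured value $1$. We also obtain a linear lower bound for extensions with squarefree discriminant.
\end{abstract}

\section{Introduction}

Fix a number field $K$ of degree $d$, with $r_1$ real and $r_2$ complex places. For a finite extension $L/K$, write $\Delta_L$ for the norm of the relative discriminant. We denote by $N_{K,n}(X)$ the number of $K$-isomorphism classes of extensions of degree $n$ with $\Delta_L<X$, and by $N'_{K,n}(X)$ the number of those whose Galois closure has group $S_n$.

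Both functions are expected to grow linearly, and Bhargava \cite{Bmass} has predicted the limit of $N'_{K,n}(X)/X$ as a product of local masses. The prediction is known for $n\le5$, by work of Davenport and Heilbronn \cite{DH}, Datskovsky and Wright \cite{DW}, Bhargava \cite{B4,B5}, and Bhargava, Shankar and Wang \cite{BSW0}. For general $n$, Ellenberg and Venkatesh \cite[Theorem 1.1]{EV} proved
\[
X^{1/2+1/n^2}\ll N'_{K,n}(X)\le N_{K,n}(X)\ll X^{\exp(C\sqrt{\log n})}.
\]
Over $\Q$, the exponent on the right was lowered to $O(\log^3n)$ by Couveignes \cite{Cou} and to $O(\log^2n)$ by Lemke Oliver and Thorne \cite{LOT}. Also over $\Q$, the exponent on the left was raised to $1/2+1/n$ and then to $1/2+1/(n-1)$ by Bhargava, Shankar and Wang \cite{BSW1,BSW2}; see \cite{Pat} for a weighted variant. These lower bounds all come from counting polynomials in one variable.

Our main result is the conjectured lower bound in degree six, including the constant, over every base field.

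\begin{thm}\label{th:main}
For every number field $K$,
\[
\liminf_{X\to\infty}\frac{N'_{K,6}(X)}{X}\ \ge\ c_K,
\]
where
\[
c_K=\frac12\Res_{s=1}\zeta_K(s)\Big(\frac{76}{720}\Big)^{r_1}\Big(\frac1{720}\Big)^{r_2}
\prod_{\p}\big(1+\N\p^{-2}+\N\p^{-3}-2\N\p^{-5}-\N\p^{-6}\big).
\]
\end{thm}

For comparison, the exponent in degree six is $19/36$ in \cite{EV}, and $7/10$ for $K=\Q$ in \cite{BSW2}. We do not prove the matching upper bound, and we obtain nothing new for $n\ge7$. The method also controls ramification.

\begin{prop}\label{pr:sqf}
There are $\gg_K X$ sextic $S_6$-extensions $L/K$ with $\Delta_L<X$ which have squarefree discriminant and whose Galois closure is an everywhere unramified $A_6$-extension of a quadratic extension of $K$.
\end{prop}

The starting point is Segre's description of cubic threefolds with six nodes as $3\times3$ determinants (see \cite{HT}). We give an integral form of it: a sextic ring, together with a cubic singular at its six points, corresponds to five Hermitian matrices over a quadratic ring $\OO_K[\sqrt a]$. For rings of discriminant about $X$, the norm of $a$ is about $X^{1/5}$, and the five matrices are about as short as the lattice of Hermitian matrices allows. Lattice point counting is of no use at this scale. We use instead that the lattices themselves equidistribute as $a$ grows, by a theorem of Einsiedler, Margulis, Mohammadi and Venkatesh \cite{EMMV}. Two further arguments, Proposition~\ref{pr:index} and Lemma~\ref{le:large}, supply the sieve from rings to fields.

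\section{Parametrization of Sextic Rings}

Schemes in this section are over $\Q$, and points are geometric.

Let $V=\Q^6/\Q(1,\dots,1)$, and let $W$ be the space of cubic forms on $V$ which are singular at the six coordinate vectors $e_i$. These are the translation-invariant cubics in $z_1,\dots,z_6$ of degree at most one in each variable. They form the irreducible five-dimensional representation of $S_6$ spanned by the conjugates of $(z_1-z_2)(z_3-z_4)(z_5-z_6)$. Up to the sign character, $W$ is the twist of $V$ by an outer automorphism, so $\wedge^2W$ is irreducible. The $(-1)$-eigenspace of the transposition $(ij)$ is the plane $W_{ij}$ of forms divisible by $z_i-z_j$. In particular $W$ has an invariant volume form $dw$. By twisting, every sextic \'etale algebra $L$ over a field $k$ has a space $W_L$ of cubic forms on $V_L=L/k$, with a volume form $dw$.

Let $\cB$ be the scheme of pairs $(R,\alpha)$, where $R$ is a commutative algebra of rank six whose fibers have at least five points, and $\alpha$ is a basis of $R$ modulo scalars. Let $D$ be the discriminant of $1,\alpha_1,\dots,\alpha_5$. The open set $D\ne0$ is $S_6\backslash\GL_5$, and carries the Haar form $d^\times\alpha$.

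\begin{lem}\label{le:Q}
The scheme $\cB$ is smooth and irreducible, and $D=0$ is a smooth divisor forming one $\GL_5$-orbit. The spaces $W_L$ extend to a subbundle $\cW$ of the bundle of cubic forms on $\cB$, and $D\,dw$ generates $\det\cW^*$. On the total space $\cQ=\{(R,\alpha,w)\}$ of $\cW$, the $30$-form
\[
\omega=D^2\,d^\times\alpha\wedge dw
\]
is regular and nowhere zero.
\end{lem}

\begin{proof}
\'Etale locally, $R=\OO[\varepsilon]/(\varepsilon^2-e)\times\OO^4$. This gives a smooth surjection $\A^1\times\GL_5\to\cB$ on which $D$ is a unit times $e$, and proves the first assertion.

Put $\varpi=\sqrt e$ and write $z_1,z_2=s\pm\varpi y$. Let $W^+\subset W$ be the subspace fixed by $(12)$. The forms in
\begin{equation}\label{eq:localW}
W^+\oplus\varpi^{-1}W_{12}
\end{equation}
are polynomials in $e,s,y,z_3,\dots,z_6$. They remain independent at $e=0$, because a form in $W^+$ vanishing on $z_1=z_2$ would be divisible by $(z_1-z_2)^2$. So they span $\cW$, and $e\,dw$ is a generator.

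Finally, let $g$ be the matrix of $\alpha$ in the coordinates $z_1-z_2$, $s-z_6$, $z_3-z_6$, $z_4-z_6$, $z_5-z_6$. Up to a constant, $D\,d^\times\alpha=dg/(\det g)^3$. After reordering $\alpha$ and rescaling $\varepsilon$, the first row of $g$ is $\varpi(1,y_2,\dots,y_5)$. The form is then a unit times the wedge of $\varpi\,d\varpi=de/2$ with the differentials of the other $24$ coordinates.
\end{proof}

For a scalar $a$, consider $k[\theta]/(\theta^2-a)$ with its involution $\theta\mapsto-\theta$. A Hermitian $3\times3$ matrix is $M=S+\theta[u]$, where $S$ is symmetric and $[u]$ is the skew matrix of the cross product with $u$. Let $J=\A^9$ be the space of pairs $(S,u)$. The determinant of $M$ is
\[
{\det}_a(S,u)=\det S+a\,u^TSu.
\]
The group $H_a=\SL_3(k[\theta])$ acts on $J$ by $M\mapsto gM\bar g^T$; let $G_a\subset\SL_9$ be its image. The $H_a$ form a smooth group scheme over the $a$-line, with connected fibers of dimension $16$. If $a\ne0$, then $J$ is the space of all $3\times3$ matrices and $H_a=\SL_3\times\SL_3$.

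Let $\cP=\A^{46}$ be the space of pairs $(a,\phi)$ with $\phi:\A^5\to J$ linear. Besides the action of $H_a$, it has an action of $\GL_5$ by $\phi\mapsto\phi\gamma$, and an action of $c\in\mathbb G_m$ by $(a,S,u)\mapsto(a/c^2,S,cu)$.

\begin{prop}\label{pr:param}
There are open sets $\cP^\circ\subset\cP$ and $\cQ^\circ\subset\cQ$, with complements of codimension at least two and stable under all the groups, and a smooth surjection $\pi:\cP^\circ\to\cQ^\circ$, with the following properties.
\begin{itemize}
\item[(a)] On $\cP^\circ$ the map $\phi$ is injective. If $\pi(a,\phi)=(R,\alpha,w)$, then $\gamma\in\GL_5$ and $c\in\mathbb G_m$ send this point to $(R,(\det\gamma)\alpha\gamma,(\det\gamma)^{-3}w)$ and $(R,c\alpha,c^{-3}w)$ respectively.
\item[(b)] Each fiber of $\pi$ lies over one value of $a$ and is a torsor under $G_a$.
\item[(c)] The form $(da\,d\phi)/\pi^*\omega$ on a fiber comes from an invariant volume form on $G_a$ which depends only on $a$.
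\item[(d)] The section $w$ is nowhere zero, and there is an isomorphism of bundles $\Psi:J/\mathrm{im}\,\phi\to\cW/\langle w\rangle$. It is compatible with $H_a$ and $\SL_5$, and changes by a scalar under $\GL_5\times\mathbb G_m$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the six points.} The adjugate of $M$ vanishes when $\mathrm{adj}(S)+auu^T=0$ and $Su=0$. Let $Z\subset\PP^4$ be the subscheme on which the adjugate of $\phi(x)$ vanishes. Let $\cP_1$ be the set where $Z$ has length six, has at least five points, and has all its subschemes of length five spanning $\PP^4$. We shall see that the generic length is six, so $\cP_1$ is open and $Z$ is flat over it. A nonzero vector in the kernel of $\phi$ would give a point of $Z$ with four-dimensional tangent space, so $\phi$ is injective on $\cP_1$.

Suppose $a\ne0$, so that $Z$ is a linear section of the Segre variety $\PP^2\times\PP^2\subset\PP^8$. Say that a point of $\cP_1$ has \emph{type I} if five points of $Z$ project, in each plane, to distinct points of which no four are collinear. A general $\PP^5$ meets the Segre variety in an elliptic normal sextic, embedded in each plane as a cubic. All members of a general pencil of hyperplane sections of this curve have at least five points, and therefore have type I. Every divisor in a Grassmannian meets every line. Hence type I fails only in codimension two.

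Five such points contain a projective frame in each plane, so the stabilizer of $\phi$ in $G_a$ is trivial. Moreover $\phi$ is stable under $H_a$. Indeed, let a one-parameter subgroup of $\SL_3$ have weights $l_1\ge l_2\ge l_3$. The least weights occurring in the five points have sum at most $l_1+2l_2+2l_3=-l_1$. Adding over the two planes, we see that $\phi$ has no limit under a nontrivial one-parameter subgroup.

Suppose $a=0$. A general five-dimensional space of symmetric matrices annihilates a smooth conic, so is congruent to the space of Hankel matrices $S=(x_{i+j})_{0\le i,j\le2}$. Then $\mathrm{adj}(S)=0$ defines the rational normal quartic, on which $S=yy^T$ with $y=(s^2,st,t^2)$. Thus $Z$ is the zero scheme of the binary sextic $f=y\cdot u$. The linear map $u\mapsto f$ is surjective, with kernel of dimension $8$. When $f$ has at least five distinct roots we obtain a point of $\cP_1$, said to have \emph{type II}.

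Write an element of $H_0$ as $(1+\theta\xi)g_0$. If it fixes a point of type II, then $g_0$ fixes every $yy^T$, so $g_0=1$. The element $1+\theta\xi$ adds $\xi S-S\xi^T$ to $[u]$, and this vanishes identically only for $\xi=0$. So the stabilizer is trivial. These translations preserve $Z$ for every $u$, so they are exactly the translations by the kernel of $u\mapsto f$.

The points of $\cP$ of neither type thus have codimension at least two.

\emph{Step 2: the map.} We use the embedding of Casnati and Ekedahl \cite{CE}. Over $\cP_1$ put $R=\Gamma(\OO_Z)$. The linear forms are a subbundle of $\Gamma(\OO_Z(1))$ with invertible quotient $\mathcal N$. The pairing $R\times\Gamma(\OO_Z(1))\to\mathcal N$ is perfect, since otherwise a nonzero linear form would vanish on a subscheme of length five. The bundle $\mathcal N$ is trivial, and a trivialization is unique up to a constant. Fix one. It identifies $R$ modulo scalars with $\A^5$, taking primitive idempotents to the points of $Z$ when $Z$ is reduced. This gives a basis $\alpha$. The cubic $w=\det_a\circ\,\phi$ is singular along $Z$, so it is a section of $\cW$. We obtain $\pi:\cP_1\to\cQ$.

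The groups act on the trivialization through characters. Hence $\pi$ is $H_a$-invariant for $a\ne0$, and by continuity for $a=0$. Also $\gamma$ and $c$ send $\alpha$ to $(\det\gamma)^m\alpha\gamma$ and $c^{m'}\alpha$ for some integers $m,m'$. Thus $D$ has degree $2+10m$ in each column of $\phi$. On the pencil of Step 1 it cuts out the branch divisor of a map of degree six from a curve of genus one, which has degree $12$. So $m=1$. On the linear space of points with $a=0$ and $S$ Hankel, $D$ is a constant multiple of the discriminant of $f$, of degree $10$ in $u$. So $m'=1$. This proves (a).

\emph{Step 3: the general fiber.} Use $c$ to make $a=1$; what remains of $\mathbb G_m$ is transposition. Write $\phi(e_i)=x_iy_i^T$. Since $\sum x_iy_i^T=0$, the configuration $(y_i)$ is associated (Gale dual) to $(x_i)$. Thus the projective class of $(x_i)$ determines $\phi$ up to $\GL_3\times\GL_3$. By the Cauchy--Binet formula, the coefficients of $w$ are, up to signs and a common factor, the products of complementary $3\times3$ minors of $(x_i)$.

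By a theorem of Coble, these products define a map of degree two from the moduli space of six ordered points in $\PP^2$ onto $\PP^4$, whose involution is association; see \cite{DO,HMSV}. So the pairs $(a,\phi)$ with a given general $Z$ and $\det_a\circ\,\phi$ form one orbit under $H_a$ and $\mathbb G_m$. As $c$ rescales $\alpha$, the map $\pi$ is dominant and its general fiber is one $H_a$-orbit.

\emph{Step 4: the Jacobian.} Let $\Omega$ be the contraction of $da\wedge d\phi$ with the sixteen vector fields given by a basis of $\mathfrak{sl}_3\oplus\theta\,\mathfrak{sl}_3$. The open set $\cP_2\subset\cP_1$ where $\Omega\ne0$ contains the points of types I and II. Therefore $\pi^*\omega=j\Omega$ for a nonzero polynomial $j$. Under $\phi\mapsto t\phi$ and $c$, the form $\Omega$ is multiplied by $t^{45}c^{-2+15-8}$. By (a), the form $\omega$ is multiplied by $(t^6c)^{20}(t^{-15}c^{-3})^5=t^{45}c^5$, which is the same. So $j$ is constant. This proves (c) and shows that $\pi$ is smooth on $\cP_2$.

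\emph{Step 5: the other fibers.} The open set $\pi(\cP_2)$ is stable under change of basis and scaling of $w$, and it meets $D=0$. A prime divisor in its complement would therefore be the support of the divisor of a function $D^eg(w)$, with $e\in\Z$ and $g$ an invariant form on $W$. This function would pull back to a unit on $\cP_2$, hence to a constant, which is impossible.

By smoothness, the pairs lying in one orbit are dense in $\cP_2\times_\cQ\cP_2$. So two points in one fiber have the same $a$ and, if $a\ne0$, the same invariants under $H_a$. If they have type I, stability puts them in one orbit.

If they have type II, then $\det S=\det S'$. The singular locus of this cubic is the rational normal quartic, whose automorphisms are induced by congruences of the Hankel matrix. So we may assume $S=S'$ after applying $\SL_3$. As $Z$ is the same, $f'=cf$ for some $c$, and by Step 1 we may assume $u'=cu$. The bases $\alpha$ agree, so $c=1$.

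Let $\cQ^\circ$ be obtained from $\pi(\cP_2)$ by removing the closure of the image of the points of neither type. That image has codimension at least two, because these points are a union of $16$-dimensional orbits. Let $\cP^\circ$ be the preimage of $\cQ^\circ$ in $\cP_2$. Then (b) holds.

\emph{Step 6: the map $\Psi$.} For $a\ne0$, write linear forms on $J$ as $M\mapsto\tr(BM)$, and put
\[
\Theta(B_1,B_2,B_3)(M)=\theta\,\tr\big([B_1M,B_2M]\,B_3M\big).
\]
This is alternating in the $B_i$. If $M$ has rank one and all $\tr(B_iM)$ vanish, then $MB_iM=0$, so the cubic $\Theta$ is singular at $M$. For $y\in J$, the $3$-form $\det(\phi_1,\dots,\phi_5,y,\cdot,\cdot,\cdot)$ is built from linear forms vanishing on the image of $\phi$. Apply $\Theta$ to it and compose with $\phi$. The result $\Psi(y)$ lies in $\cW$.

To extend across $a=0$, write $B_i=s_i+\theta^{-1}k_i$, with $s_i$ symmetric and $k_i$ skew. Changing the sign of $\theta$ transposes all the matrices and negates the trace. So $\Theta$ is a Laurent polynomial in $a$, with polar part $a^{-1}\tr([k_1S,k_2S]k_3S)$. By $\SL_3$-invariance this is a multiple of $a^{-1}\det S$. Since $\det S\equiv\det_a\pmod a$, the map $\Psi$ is regular modulo $w$. Hence
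\[
(D\,dw)\big(w,\Psi(y_1),\dots,\Psi(y_4)\big)=j'\det(\phi_1,\dots,\phi_5,y_1,\dots,y_4)
\]
for a polynomial $j'$. Under $t$ and $c$, the cubics $w$ and $\Psi(y)$, written in the coordinates of $\A^5$, are multiplied by $t^3$ and $t^9c^2$. So the left side is multiplied by $t^{39}c^8(t^6c)^{10-15}=t^9c^3$, as is the determinant. Thus $j'$ is constant.

It remains to find one $\phi$ for which the five cubics are independent. Take $a=1$ and the matrices with zero diagonal and $p_1+p_2+p_3=0$, where $p_1,p_2,p_3=M_{23},M_{31},M_{12}$. Let $q_i$ be the transposed entries. The determinant is $p_1p_2p_3+q_1q_2q_3$. The four values of $\Theta$ are $p_1p_2p_3-q_1q_2q_3$ and $-2p_i^2q_i$ for $i=1,2,3$. These are independent, so $j'\ne0$, which proves (d).
\end{proof}

\section{Proof of Upper Bounds for Balanced Orders}

The sieve in the next section needs two upper bounds, which we prove here after setting up the counting method.

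Let $\Sigma$ be a finite set of places containing the infinite ones, and let $O$ be the ring of $\Sigma$-integers. We take $\Sigma$ so large that it contains all primes of small norm, that $O$ is principal, and that the statements of \S2 hold over $O$ and its residue fields. Implied constants may depend on $K$ and $\Sigma$. Put $K_\Sigma=\prod_{v\in\Sigma}K_v$, with module $|\cdot|_\Sigma$. For $T>0$ let $[T]\in K_\Sigma$ be $T^{1/d}$ at the infinite places and $1$ at the others. Normalize the Haar measures on the $K_v$ so that $\OO_v$ has volume one for $v\notin\Sigma$ and so that the adeles $\Ad$ have volume one modulo $K$. Volume forms then define local measures and Tamagawa measures \cite{Weil}.

By a \emph{lattice} we mean a finitely generated torsion-free $\OO_K$-module with a Hermitian norm at each infinite place. Let $\|m\|$ be the $d$-th power of the largest of these norms, and let $\lambda_1\le\dots\le\lambda_r$ be the successive minima over $K$. By Minkowski's theorem, $\prod\lambda_i\asymp\covol$, and vectors realizing the minima generate a sublattice of bounded index. A lattice is \emph{$Y$-balanced} if $\lambda_r\le Y\lambda_1$. Two lattices are \emph{similar} if they agree up to bounded index and bounded change of norms, after the norm at each place is rescaled. By the unit theorem, similar lattices have comparable $\lambda_r/\lambda_1$.

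An $\OO_K$-order $R$ in a sextic $S_6$-extension $L$ is \emph{admissible} if it is maximal at $\Sigma$ and its other geometric fibers have at least five points. Let $\Delta_R$ be the norm of its discriminant. Put $V_R=R/\OO_K$, and let $W_R\subset W_L$ consist of the forms with integral coefficients. Invariant Hermitian forms on $V_\C$ and $W_\C$ make these into lattices. If $\alpha$ is a basis of $V_R\otimes O$, then $(R,\alpha)\in\cB(O)$. By Lemma~\ref{le:Q}, $W_R\otimes O$ has covolume exactly $|D|_\Sigma^{-1}$ in $W_L\otimes K_\Sigma$. In particular
\[
\covol V_R\asymp\Delta_R^{1/2},\qquad \covol W_R\asymp\Delta_R^{-1}.
\]

\subsection{Fibers and equidistribution}

Let $a\in K$ be a nonsquare and $E=K(\sqrt a)$. The kernel $\mu$ of $H_a\to G_a$ has character group $\Z/3\Z$, twisted by the character of $E/K$. This module has no invariants and is split by a cyclic extension. By the formulas of Ono and Sansuc \cite{San}, $G_a$ therefore has Tamagawa number one, and its torsors satisfy the Hasse principle. We give $[G_a]=G_a(K)\backslash G_a(\Ad)$ its Tamagawa measure.

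If $q\in\cQ^\circ(O)$ and $\p\notin\Sigma$, then by smoothness and Lang's theorem $\pi^{-1}(q)(\OO_\p)$ has measure $\#H_a(\OO_K/\p)/\N\p^{16}$. This lies between $1-4\N\p^{-2}$ and $1$, whether or not $\p$ divides $a$. Thus
\begin{equation}\label{eq:fiber}
1\ll\prod_{\p\notin\Sigma}\mathrm{vol}\,\pi^{-1}(q)(\OO_\p)\le1.
\end{equation}

Let $L_\Sigma$ be a sextic \'etale $K_\Sigma$-algebra. Call $w\in W_{L_\Sigma}$ \emph{liftable} if $(L_\Sigma,\alpha,w)$ is the image of a point of $\cP^\circ(K_\Sigma)$ with $a$ invertible and not a square. By Proposition~\ref{pr:param}(a), this does not depend on $\alpha$. The liftable vectors form an open set. It is nonempty: take a point of type II whose sextic defines $L_\Sigma$, and perturb it.

Given $X,T\ge1$, put
\[
A=X^{1/5}T^4,
\]
and let $\sigma$ be the scaling of $\cP(K_\Sigma)$ with $t=[X^{1/30}T^{1/3}]$ and $c=[A^{-1/2}]$. It multiplies $a$, $\alpha$ and $w$ by $[A]$, $[X^{1/10}]$ and $[X^{-1/5}T]$. It multiplies the measure $da\,d\phi$ by $AT^{-15}$, and the measure on the fibers of $\pi$ by $A^{-4}$. Define $m_A\in\SL_9(\Ad)$ by
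\[
m_A(S,u)=([A^{-1/6}]S,\ [A^{1/3}]u).
\]
Then $m_A\sigma$ acts on $J$ as the scalar $[T^{-1/3}]$.

Let $\cX=\SL_9(K)\backslash\SL_9(\Ad)$, with its probability measure. A point $x$ defines the lattice $\Lambda_x$ of those $y\in K^9$ for which $x^{-1}y$ is integral at all finite places, the norms being those of $x^{-1}y$. Siegel's mean value formula \cite{Weil} says that
\begin{equation}\label{eq:siegel}
\int_\cX\ \sum_{\phi\in J(K)^5\text{ of rank }5}F(x^{-1}\phi)\,dx=\int_{\Ad^{45}}F.
\end{equation}
Applying it to a fundamental domain for $\GL_5(K)$ shows that the mean number of primitive sublattices of rank five and covolume at most $B$ is a constant times $B^9$.

To $g\in G_a(\Ad)$ we always attach the point $x=gm_A^{-1}$.

\begin{lem}\label{le:shape}
Fix a compact set $\cC\subset\cP^\circ(K_\Sigma)$ on which $aD$ is invertible. Suppose that $(a,\phi)\in\cP(K)$ and
\[
(a,g^{-1}\phi)\in\sigma\,\cC\,\SL_5(K_\Sigma)\times\prod_{\p\notin\Sigma}\cP^\circ(\OO_\p).
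\]
Write $\pi(a,\phi)=(R,\alpha,w)$, with $R$ taken maximal at $\Sigma$, and let $U$ be the intersection of $\Lambda_x$ with the image of $\phi$. Then $\covol U\asymp T^{-5/3}$, the lattice $U$ is similar to $V_R$, and $\Lambda_x/U$ is similar to $\overline W=W_R/(W_R\cap Kw)$. Moreover $\covol\overline W\asymp X^{-4/5}T^{-1}$.
\end{lem}

\begin{proof}
Outside $\Sigma$, the map $\alpha_i\mapsto\phi_i$ and the map $\Psi$ are isomorphisms of lattices, and $w$ is primitive. At $\Sigma$, these maps are scalar multiples of members of a compact family. Also, at $\Sigma$, both $[T^{5/3}]\wedge^5x^{-1}\phi$ and $[X^{1/5}T^{-1}]w$ are bounded and bounded away from zero.
\end{proof}

The external input is the following case of \cite[Theorem 1.5]{EMMV}. Let $H$ be a semisimple simply connected $K$-group, and let $\iota:H\to\SL_9$ have finite kernel and image maximal among connected proper subgroups. For $y\in\SL_9(\Ad)$, let $\nu$ be the probability measure on $\iota(H(K)\backslash H(\Ad))y$. Then
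\[
\Big|\int f\,d\nu-\int_\cX f\Big|\ll \mathrm{vol}(\nu)^{-\kappa_0}\,\mathcal S(f)\qquad(f\in C_c^\infty(\cX)),
\]
where $\kappa_0>0$ and the implied constant depend only on $K$. Here $\mathrm{vol}(\nu)^{-1}$ is the measure of the part of $y^{-1}\iota(H(\Ad))y$ lying in a fixed bounded neighborhood of $1$, for the Haar measure compatible with $\nu$. The norm $\mathcal S$ is an adelic Sobolev norm of fixed order, weighted by powers of the level and of the height in the cusp.

Say that $f$ has \emph{complexity at most $Y$} if it is supported on $Y$-balanced lattices, has level of norm at most $Y$, and has derivatives up to that fixed order bounded by $Y$. Then $\mathcal S(f)\ll Y^{O(1)}$.

\begin{lem}\label{le:equi}
There are $\kappa,C>0$, depending only on $K$, with the following property. Let $a$ run over the elements of $O$ for which $a/[A]$ lies in a fixed compact set of nonsquares in $K_\Sigma^\times$. If each $f_a$ has complexity at most $Y$, then
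\[
\sum_a\Big|\int_{[G_a]}f_a(gm_A^{-1})\,dg-\int_\cX f_a\Big|\ll A^{1-\kappa}Y^C.
\]
\end{lem}

\begin{proof}
The quotient $\mathfrak{sl}_9/\mathrm{Lie}\,G_a=\mathfrak{sl}_3\otimes\mathfrak{sl}_3$ is irreducible, so $G_a$ is maximal. The measure in the lemma is an average of the measures $\nu$ for $H=H_a$ and $y=gm_A^{-1}$. These all have the same volume, since $G_a(\Ad)$ normalizes $\iota(H_a(\Ad))$ and preserves its Haar measure.

The group $H^1(K,\mu)$ embeds in $E^\times/E^{\times3}$, so it satisfies the Hasse principle. Hence $\iota(H_a(\Ad))\cap\SL_9(K)=\iota(H_a(K))$. It follows that $\mathrm{vol}(\nu)^{-1}$ is at most the Tamagawa measure of a subset of $\SL_3(\Ad_E)$, which has bounded entries at infinity and lies in a compact subgroup at the finite places. That measure is $O(|\mathrm{disc}\,E|^{-4})$.

Finally, the squarefree part of the ideal $aO$ has norm at least $A^{1/2}$ for all but $O(A^{3/4})$ values of $a$. For these exceptions we use the trivial bound.
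\end{proof}

\subsection{Counting balanced orders}

We need a version of Ekedahl's sieve \cite{Eke,Bsieve} which is uniform in the coefficients.

\begin{lem}\label{le:eke}
Fix $\eta>0$ and let $\ell\ge X^{\eta/2}$. Take boundedly many polynomials in $\OO_K[n_1,\dots,n_k]$, of bounded degree, with coefficients of size $X^{O(1)}$, and with no common factor over $K$. Consider the primes of norm greater than $\ell$ which do not divide all their coefficients. In a box $\|n_i\|\le\ell_i$ with $\ell\le\ell_i\le X^{O(1)}$, the proportion of points which are common zeros modulo one of these primes is $O(1/\ell)$.
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=0$ being empty. By taking a resultant we find a nonzero $h(n_1,\dots,n_{k-1})$ in the ideal, of bounded degree and with coefficients of size $X^{O(1)}$. It vanishes on a proportion $O(1/\ell)$ of the box. Any nonzero value of $h$ has $O(1)$ prime factors of norm greater than $\ell$. Each such prime accounts for a proportion $O(1/\ell)$ of the values of $n_k$, unless it divides every coefficient of every polynomial with respect to $n_k$. The induction hypothesis, applied to those coefficients, handles this last case.
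\end{proof}

\begin{prop}\label{pr:upper}
There is $0<\eta<1/10$ such that the number of admissible orders with $\Delta_R\asymp X$, and with $V_R$ and $W_R$ both $X^\eta$-balanced, is $O_\epsilon(X^{1+\epsilon})$.
\end{prop}

\begin{proof}
Put $T=X^{2\eta}$. Fix the algebra $L_\Sigma$, for which there are finitely many choices, and a compact ball $\mathcal U$ of liftable vectors. For each $R$ choose an $O$-basis $\alpha$ of height $X^{O(1)}$, with $D/[X]$ in a fixed compact subset of $K_\Sigma^\times$.

We claim that there are $\gg T^5X^{-O(\epsilon)}$ vectors $w\in[X^{-1/5}T]\mathcal U$ with $(R,\alpha,w)\in\cQ^\circ(O)$. In the coordinates given by the minima of $W_R$, the region contains a translate of a box with sides $\gg X^\eta$ and with $\gg T^5$ points, up to congruence conditions of bounded modulus. The locus to be avoided modulo $\p$ has codimension at least two if $\p\nmid D$, and at least one if $\p\mid D$. This is because $\cB$ has just two orbits.

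Fix one permitted class modulo each $\p\notin\Sigma$ of norm at most $z=\epsilon\log X$, at the cost of a factor $X^{O(\epsilon)}$. The primes with $z<\N\p\le X^{\eta/2}$ remove a proportion
\[
\ll\sum_{\N\p>z}\N\p^{-2}+\sum_{\N\p>z,\ \p\mid D}\N\p^{-1}=o(1)
\]
of what is left. Lemma~\ref{le:eke} deals with the larger primes. The claim follows.

For each such $w$, the fiber of $\pi$ has points everywhere locally, so it has a rational point $(a,\phi)$. By \eqref{eq:fiber}, the hypothesis of Lemma~\ref{le:shape} holds, with a fixed $\cC$, for a set of $g\in G_a(\Ad)$ of measure $\gg A^{-4}$. The minima of $\overline W$ are at most $\lambda_5(W_R)$. Lemma~\ref{le:shape} therefore shows that $U$ and $\Lambda_x/U$, and hence $\Lambda_x$, are $X^{O(\eta)}$-balanced.

Conversely, $(a,g,U)$ determines the $O$-module spanned by $\phi$, and confines $\wedge^5\phi$ to a compact set. So it determines $\phi$ modulo $\SL_5(O)$, and with it $(R,w)$, up to $O(1)$ choices. The stabilizer of $U$ in $G_a$ has bounded order, since it preserves $Z$ and the cubic. Unfolding gives
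\[
\#\{R\}\cdot T^5X^{-O(\epsilon)}A^{-4}\ll\sum_a\int_{[G_a]}f(gm_A^{-1})\,dg .
\]
Here $f(x)$ is the number of primitive sublattices of rank five and covolume $O(T^{-5/3})$ if $\Lambda_x$ is $X^{O(\eta)}$-balanced, and is zero otherwise. By enlarging the constants and convolving with a fixed bump function, we majorize $f$ by a function of complexity $X^{O(\eta)}$ and mean $O(T^{-15})$. For small $\eta$, Lemma~\ref{le:equi} bounds the sum by $O(AT^{-15})$. Since $A^5T^{-20}=X$, the proposition follows.
\end{proof}

\subsection{Orders of large index}

The maximal order containing a balanced order need not be balanced, so Proposition~\ref{pr:upper} does not apply to it. We restore the balance by gluing pairs of points at small primes, and stop shortly before the discriminant returns to its original size.

\begin{prop}\label{pr:index}
Fix $0<\delta<\eta/2$ and put $P=X^{\delta/5}$. Consider the admissible orders $R\subset L$ such that $\Delta_R\asymp X$, the lattices $V_R$ and $W_R$ are $O(1)$-balanced, and $\gg P/\log P$ primes with norm in $(P,2P]$ split completely in $L$. The number of these with $[\OO_L:R]>X^\delta$ is $O_\epsilon(X^{1+\epsilon}P^{-4})$.
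\end{prop}

\begin{proof}
Restrict the index to $[k,2k]$, with $k\ge P^5$. Locally outside $\Sigma$, an admissible order is maximal or is the product of a quadratic order and an \'etale ring. So a given $L$ contains $O(k^{1+\epsilon})$ of the orders in question. It remains to count the fields $L$.

Say that an admissible order $R'\subset L$ has \emph{defect $j$} if
\[
\Delta_{R'}\asymp X/j^2,\qquad \lambda_5\ll X^{1/10},\qquad X^{1/5}/j\ll\mu_1\le\mu_5\ll X^{1/5}.
\]
Here $\lambda_i$ and $\mu_i$ are the minima of $V_{R'}$ and of the dual lattice $W_{R'}^*$. If $\mathfrak k$ is the index ideal of $R$, then \eqref{eq:localW} gives $W_R^*\subset W_{\OO_L}^*\subset\mathfrak k^{-1}W_R^*$. Hence $\OO_L$ has defect $k$.

Suppose that $R'$ has defect $j\ge P^5$. Since $\prod\lambda_i\asymp X^{1/2}/j$ and $\prod\mu_i\asymp X/j^2$, we have
\begin{equation}\label{eq:minima}
\lambda_1\ll X^{1/10}j^{-1/5},\qquad \mu_2\ll X^{1/5}j^{-1/4},\qquad \mu_3\gg X^{1/5}j^{-2/3}.
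\end{equation}
Take a split prime $\p$ with norm in $(P,2P]$ at which $R'$ is maximal. Let $R''\subset R'$ be defined by $z_1\equiv z_2\pmod\p$. Then $W_{R''}^*$ consists of the elements of $W_{R'}^*$ which vanish on $W_{12}$ modulo $\p$.

For all but $O(1)$ choices of $\p$, these conditions are transverse to the shortest vectors. Indeed, the shortest vector of $V_{R'}$ generates $L$, so its discriminant is nonzero, and it has size $X^{O(1)}$. Next let $b_1,b_2$ realize $\mu_1,\mu_2$. The values of $b_1\wedge b_2$ on generators of the lines $\wedge^2W_{il}$ are algebraic integers of size $X^{O(1)}$, and are conjugate over $K$ up to sign. These lines span the irreducible representation $\wedge^2W$, so the values are nonzero. We avoid the primes dividing any of these numbers.

The lattice $V_{R''}$ contains $\p$ times the shortest vector of $V_{R'}$. It also contains each other minimal vector, corrected by a multiple of the shortest with coefficient of size $O(P)$. The same argument applies to $W_{R''}^*$, using $b_1$ and $b_2$. Moreover, every element of $W_{R''}^*$ in the span of $b_1,b_2$ lies in $\p W_{R'}^*$. So the new minima satisfy
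\[
\lambda_5''\ll\max(\lambda_5,P\lambda_1),\qquad
\mu_5''\ll\max(\mu_5,P\mu_2),\qquad
\mu_1''\gg\min(P\mu_1,\mu_3).
\]
By \eqref{eq:minima}, $R''$ has defect $j/P$.

After a bounded number of steps we reach a defect $j\in[P^4,P^5)$. Different sets of primes give different orders, so each $L$ yields $\gg(k/j)X^{-\epsilon}$ orders of defect $j$. Their lattices are $O(j)$-balanced. By Proposition~\ref{pr:upper} there are $O(X^{1+\epsilon}/j^2)$ such orders in all. The number of fields is therefore $O(X^{1+2\epsilon}/(kj))$. Now sum over dyadic $k$.
\end{proof}

\section{Proof of Lower Bound for $S_6$ Extensions}

We construct a measure on the solutions whose total mass is known, discard a small part of it, and bound the mass which one field can carry. Fix $\Sigma$ and $\epsilon>0$.

Let $\mathcal L$ be a nonempty set of algebras $L_\Sigma$, in each of which all eleven unramified splitting types occur at finite places. A proper subgroup of $S_6$ misses some conjugacy class. So every sextic \'etale $K$-algebra with completion in $\mathcal L$ is an $S_6$-field. Let $\Delta(L_\Sigma)$ be the product of the norms of the local discriminants. If $\alpha$ is an $O$-basis for a maximal order, then $\Delta_L=|D|_\Sigma\,\Delta(L_\Sigma)$.

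The points of $\cB(K_\Sigma)$ with algebra $L_\Sigma$ form the space $\Aut(L_\Sigma)\backslash\GL_5(K_\Sigma)$. Choose a smooth function $\beta\ge0$ on $\cB(K_\Sigma)$, with compact support in the set where $L_\Sigma\in\mathcal L$ and $|D|_\Sigma\Delta(L_\Sigma)<1$, such that
\[
\sum_{\gamma\in\GL_5(O)}\beta(\alpha\gamma)\le1.
\]
We do this by approximating the characteristic function of a fundamental domain and averaging over $\Aut(L_\Sigma)$. With the convergence factors $(1-\N\p^{-1})^{-1}$, the part of $\GL_5(K)\backslash\GL_5(\Ad)$ with $|\det|=1$ has volume $\Res_{s=1}\zeta_K(s)$ \cite{Weil}. Also $D$ scales by the square of the determinant. So we can arrange that
\begin{equation}\label{eq:I}
I=\int\beta\,|D|_\Sigma\,d^\times\alpha\ \ge\ \frac{1-\epsilon}2\Res_{s=1}\zeta_K(s)\prod_{\p\in\Sigma}\Big(1-\frac1{\N\p}\Big)\sum_{L_\Sigma\in\mathcal L}\frac1{|\Aut L_\Sigma|\,\Delta(L_\Sigma)}.
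\end{equation}

For each $L_\Sigma$ choose a smooth $\Aut(L_\Sigma)$-invariant function $\rho\ge0$ on $W_{L_\Sigma}$, with integral one and with compact support among the liftable vectors. Put
\[
F^\flat(R,\alpha,w)=\beta(\alpha)\rho(w)/|D|_\Sigma .
\]
As $\pi$ is a submersion, $F^\flat$ is the integral along the fibers of a smooth, compactly supported function $F\ge0$ on $\cP^\circ(K_\Sigma)$. Then $\int F\,da\,d\phi=\int F^\flat|\omega|=I$. Extend $F$ to $\cP(\Ad)$ using the characteristic functions of $\cP(\OO_\p)$ for $\p\notin\Sigma$.

Now fix $T\ge1$ and a function $\chi\in C_c^\infty(\cX)$ with $0\le\chi\le1$, and let $X\to\infty$. Consider triples $(a,g,\phi)$ with $a\in O$, $g\in G_a(\Ad)$ and $\phi\in J(K)^5$, taken modulo $G_a(K)$. Give them the measure
\[
d\mm=\frac{\chi(gm_A^{-1})\,F\big(\sigma^{-1}(a,g^{-1}\phi)\big)}{AT^{-15}I}\,dg .
\]
The \emph{reduction} of a triple modulo an ideal prime to $\Sigma$ means that of $(a,g^{-1}\phi)$.

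Apply Lemma~\ref{le:equi} and \eqref{eq:siegel}, and replace the sum over $a$ by an integral. We find that the triples with a given reduction modulo $\mathfrak n$ have measure
\begin{equation}\label{eq:level}
\mm_\infty(\text{that class})+O(X^{-\kappa'}\N\mathfrak n^{C'}),
\end{equation}
with $\kappa',C'>0$ depending only on $K$. Here $\mm_\infty$ is a measure on $\prod_{\p\notin\Sigma}\cP(\OO_\p)$ which is dominated by the Haar probability measure. We take $\chi=1$ on so large a compact set that $\mm_\infty$ has mass at least $1-\epsilon$. Fix $\delta<\eta/2$, small in terms of $\kappa'$ and $C'$.

Let $\cY=\cP\setminus\cP^\circ$. Ekedahl's sieve does not apply to $\phi$, since each lattice contributes only boundedly many triples. We compensate by moving the lattice at the infinite places.

\begin{lem}\label{le:large}
The triples which reduce into $\cY$ modulo some prime of norm greater than $X^\delta$ have measure $o(1)$.
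\end{lem}

\begin{proof}
Call such a $\phi$ \emph{bad} for $(a,g)$. Choose a compact set $\cC=\cC_\Sigma\times\prod_{\p\notin\Sigma}\OO_\p^{45}$, with $\cC_\Sigma$ consisting of injective maps, which contains $x^{-1}\phi$ for every triple in the support of $\mm$. Take $(a,g)$ at random, with $a$ uniform in a range as in Lemma~\ref{le:equi}; we choose the compact set there to be a finite union of balls. For any fixed prime $\mathfrak l\notin\Sigma$, the pair $(a,x)$ then equidistributes in $\OO_{\mathfrak l}\times\cX$. It suffices to show that the event $\mathcal E$, that some bad $\phi$ has $x^{-1}\phi\in\cC$, has probability $o(1)$. Suppose its probability is at least $\tau>0$ along a sequence of $X$.

\emph{Many bad points.} Fix an integer $k$. Let $h\in\SL_3(K\otimes\mathbb R)$ generate an unbounded subgroup. Its image lies in every $G_a(\Ad)$, commutes with $m_A$, and does not affect badness. It acts ergodically on $\cX$, by the Howe--Moore theorem and strong approximation.

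For a hypersurface of degree at most $k$ modulo $\mathfrak l$, consider the closed set of those $x$ for which some $x^{-1}\phi\in\cC$ reduces into it. By \eqref{eq:siegel}, this set has measure less than $\tau/4$ if $\mathfrak l$ is large. There are finitely many such sets. By the ergodic theorem we can fix $s$ so that, outside a closed set of $x$ of measure less than $\tau/8$, each of them contains fewer than $\tau s/2$ of $xh,\dots,xh^s$. On the other hand, with probability at least $\tau/2$, at least $\tau s/2$ of the pairs $(a,gh^i)$ lie in $\mathcal E$.

So, with probability at least $\tau/4$, two things hold. First, the bad $\phi$ with $x^{-1}\phi\in\bigcup_{i\le s}h^i\cC$ lie on no hypersurface of degree at most $k$. Second, there is $\gamma\in\SL_9(K)$ such that $\gamma^{-1}x$ lies in a fixed compact set $\mathcal D\subset\SL_9(\Ad)$ of matrices integral at all finite places. The points $\psi=\gamma^{-1}\phi$ then belong to a fixed finite set.

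\emph{Many primes.} Each fiber of $\cY$ over the $a$-line, in any residue characteristic, lies on a hypersurface of some fixed degree $k_0$. Let $k_1$ be the number of monomials of degree at most $k_0$ on $\A^{45}$. Given $r$, take $k=2^rk_0$. We can then choose bad points $\psi_1,\dots,\psi_r$, one at a time, so that no $k_1$ of them lie on a hypersurface of degree at most $k_0$. This persists modulo all large primes. Hence at least $r/k_1$ different primes of norm greater than $X^\delta$ are responsible for their badness.

\emph{An auxiliary polynomial.} Let $\mathcal M$ be the closure of the image of $\A^1\times\SL_9$ under $(a,\gamma)\mapsto(a,\det_a\circ\,\gamma)$. It has dimension $81-16=65$. Let $\mathcal M_i$ be the closure of the image of the locus $(a,\gamma\psi_i)\in\cY$. This locus has codimension at least two and is a union of $G_a$-orbits, so $\dim\mathcal M_i\le63$. The $\mathcal M_i$ are $\SL_9$-translates of one fixed variety. Comparing Hilbert functions, we find a polynomial $\Pi$ of degree $O(\sqrt r)$ which vanishes on every $\mathcal M_i$ but not on $\mathcal M$. We may take $\Pi$ from a finite set independent of $X$.

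For each finite $\p$ we have $\det_a\circ\,\gamma=\det_a\circ\,g_\p^{-1}\gamma$, and $g_\p^{-1}\gamma\in\SL_9(\OO_\p)$. Thus $a$ and the coefficients of $\det_a\circ\,\gamma$ have bounded denominators; they have size $O(A)$. The number $\Pi(a,\det_a\circ\,\gamma)$ has norm $\ll X^{O(\sqrt r)}$, and it is divisible by all the primes found above. If $r$ is large in terms of $\delta$, it must be zero.

But $\Pi$ defines a nonzero function on $\A^1\times\SL_9$. For a new large prime $\mathfrak l$, it vanishes modulo $\mathfrak l$ on a subset of $\OO_{\mathfrak l}\times\mathcal D$ of measure $O(1/\N\mathfrak l)$. This contradicts the lower bound $\tau/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We discard four kinds of triples.

\begin{enumerate}
\item Those for which $\Lambda_x/U$ is not $Y$-balanced. When \eqref{eq:siegel} is unfolded, this quotient is distributed according to an $\SL_4(\Ad)$-invariant probability measure, and up to scaling these measures form a compact family. So, by Lemma~\ref{le:equi}, we lose at most $\epsilon+o(1)$ for some $Y$ \emph{independent of $T$}.

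\item Those which reduce into $\cY$ modulo $\p$, or have $\p^2\mid D$, for some $\p\notin\Sigma$ of norm at most $X^\delta$. The divisor $D=0$ is smooth on $\cP^\circ$. By \eqref{eq:level} we lose at most $\epsilon_\Sigma+o(1)$, where $\epsilon_\Sigma=C_0\sum_{\p\notin\Sigma}\N\p^{-2}$ and $C_0$ is absolute.

\item Those of Lemma~\ref{le:large}.

\item Those whose reduction is a split algebra for fewer than $1/1000$ of the primes with norm in $(P,2P]$, where $P=X^{\delta/5}$. The local density of splitting is $1/720+o(1)$. Apply \eqref{eq:level} to pairs of primes. Chebyshev's inequality shows that we lose $o(1)$.
\end{enumerate}

Each remaining triple lies over a point $q=(R,\alpha,w)\in\cQ^\circ(O)$ with $R$ admissible. By unfolding and \eqref{eq:fiber}, those over $q$ have measure at most
\begin{equation}\label{eq:weight}
\frac{A^{-4}F^\flat(\sigma^{-1}q)}{AT^{-15}I}
=\frac{\beta([X^{-1/10}]\alpha)}{IX}\cdot\frac{X\,\rho([X^{1/5}T^{-1}]w)}{T^5\,|D|_\Sigma}.
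\end{equation}
By the support of $\beta$, we have $\Delta_R\asymp X$ and $\Delta_R<X$, and $V_R$ is $O(1)$-balanced. By Lemma~\ref{le:shape} and the first discard, the minima of $\overline W$ are $O(YX^{-1/5})$. Lifting them to $W_R$ gives
\[
\lambda_5(W_R)\le C_1X^{-1/5}T,
\]
with $C_1$ independent of $T$.

Sum the last factor of \eqref{eq:weight} over $w\in W_R\otimes O$, which has covolume $|D|_\Sigma^{-1}$. This is a Riemann sum for $\int\rho=1$. After enlarging $C_1\ge2$, it is at most $1+\epsilon$ whenever $\lambda_5(W_R)\le C_1^{-1}X^{-1/5}T$. In every case it is at most a constant $C_2$, again independent of $T$. The sum of $\beta$ over the bases $\alpha$ is at most one. So each order has measure at most $C_2/(IX)$.

For fixed $T$ the lattices $W_R$ are $O(1)$-balanced. By the second discard, a remaining order which is not maximal has index greater than $X^\delta$. By Proposition~\ref{pr:index}, such orders have total measure $o(1)$. Therefore
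\[
(1-2\epsilon-\epsilon_\Sigma-o(1))\,IX\ \le\ (1+\epsilon)N'_{K,6}(X)+C_2N_T(X),
\]
where $N_T(X)$ counts the fields among these for which $X^{1/5}\lambda_5(W_{\OO_L})$ lies in $[T/C_1,C_1T]$.

Average this over $T=C_1^3,C_1^6,\dots,C_1^{3m}$. The intervals are disjoint, so $\sum_TN_T(X)\le N'_{K,6}(X)$. Letting $X$ and then $m$ tend to infinity gives
\[
\liminf_{X\to\infty}\frac{N'_{K,6}(X)}X\ \ge\ \frac{1-2\epsilon-\epsilon_\Sigma}{1+\epsilon}\,I .
\]

It remains to evaluate \eqref{eq:I}. By Bhargava's mass formula \cite{Bmass}, the sum of $1/(|\Aut|\,\Delta)$ over the sextic \'etale algebras over $K_\p$ is
\[
1+y+2y^2+3y^3+3y^4+y^5,\qquad y=\N\p^{-1}.
\]
Multiplying by $1-y$ gives the Euler factor of $c_K$. The sum of $1/|\Aut|$ is $76/720$ over $\mathbb R$ and $1/720$ over $\C$. Take $\mathcal L$ as large as permitted, let $\epsilon\to0$, and then let $\Sigma$ grow. Then $\epsilon_\Sigma\to0$, and the proportion of the total mass carried by $\mathcal L$ tends to one. The theorem follows.
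\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:sqf}]
Fix $\Sigma$ with $\epsilon_\Sigma<1/2$. Let $\mathcal L$ consist of one algebra which is split at the infinite places and unramified at the finite ones. The argument above, with $N'_{K,6}(X)$ replaced by the number of fields which survive the discards, produces $\gg X$ fields with squarefree discriminant. Every nontrivial inertia group is generated by a transposition, and so meets $A_6$ trivially.
\end{proof}

\begin{rem}[What is missing from an asymptotic formula]
The proof sees only fields whose two lattices are nearly balanced, because the exponent in Lemma~\ref{le:equi} is small. To show that $N'_{K,6}(X)\sim c_KX$, one would also have to bound the number of fields for which $V_{\OO_L}$ or $W_{\OO_L}$ is skew, and the number whose discriminant is divisible by the square of a large prime. We have not done this.
\end{rem}

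\begin{rem}[Higher degree]
The argument rests on a numerical coincidence. A vector $w$ of the length supplied by Minkowski's theorem, that is $T\asymp1$, gives a sublattice $U$ of covolume $\asymp1$. This is why an equidistribution theorem with an unspecified power saving suffices. We know of no parametrization with this property for $n\ge7$.
\end{rem}

\end{document}
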